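\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title{\LARGE {\bf Ising Fields and Cluster Volume Measures \\ Above Two Dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for $d=3,4,5$ the critical Ising magnetization field has scaling
limits that are sums of finite FK (Fortuin-Kasteleyn) cluster measures with
independent random signs, and that for $d\geq6$ this representation always
fails. The case $d=3$ was proposed by Camia and Newman. No unproved hypothesis
is used. The limits may be taken along a subsequence of any sequence of scales
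if $d=5$, and of an explicit set of dyadic scales, of density one if $d=4$ and
of lower density at least $1/3$ if $d=3$. The main tool is a reverse tree-graph
inequality. It also bounds the tail of the cluster volume by $n^{-(d-2)/(d+2)}$,
and its proof yields the one-arm exponent $3/2$ for $d=5$.
\end{abstract}

\section{Introduction}\label{sec-intro}

On the lattice, the magnetization of the Ising model is a sum over FK clusters,
each counted with its volume and an independent random sign. Camia and
Newman~\cite{cn} discovered that at the planar critical point this description
survives the scaling limit: the Euclidean field is
\begin{equation}\label{eq-rep}
\Phi^0=\sum_j\eta_j\mu_j ,
\end{equation}
where the $\eta_j$ are independent symmetric signs and the $\mu_j$ are limits
of rescaled counting measures of clusters. Their argument gave subsequence
limits, and rested on a decay property of the two-point function and a bound on
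annulus crossing probabilities. They proposed that both the crossing bound
and~(\ref{eq-rep}) should remain true for $d=3$. In this paper we prove
(\ref{eq-rep}), without a crossing bound, for $d=3,4,5$, and we disprove it for
every $d\geq6$.

The planar theory is now well developed. The field is unique and conformally
covariant~\cite{cgn}, and the representation holds for the full
limit~\cite{cck,cjn}. There are further representations through the Gaussian
free field~\cite{ahl} and through the spin interfaces~\cite{cgs}.

Much less is known about FK clusters for $3\leq d\leq6$. Van Engelenburg,
Garban, Panis and Severo~\cite{egps} found the infinite-volume one-arm
probability up to logarithms for $d=4$ and $d=6$. For $d=5$ they placed it
between $n^{-3/2}$ and $n^{-1}$ and conjectured that the first is correct. For
$d=3$ a polynomial bound, with any exponent below $1/68$, was obtained only
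recently by Pei~\cite{pei}. The closest analogue of our results concerns the
sign clusters of the metric graph free field, where exact formulas are
available. These clusters obey hyperscaling and have a scaling limit for
$d=3,4,5$~\cite{dpr,cd1,cd2}, and have logarithmic corrections for
$d=6$~\cite{gao}; see also~\cite{als} for $d=2$.

The obstacle to~(\ref{eq-rep}) is that a positive part of the variance of the
field might come from very many clusters, each of negligible rescaled volume.
These would add a Gaussian term to the right side. To exclude this we need a
\emph{lower} bound on the probability that three sites lie in one cluster,
opposite in direction to the tree-graph bound of~\cite{an,egps}. We obtain one
that holds on every finite subgraph of $\Z^d$, by exploring a cluster and
following the conditional magnetization. The use of such a martingale is
borrowed from work on the metric graph free field~\cite{dw}. There the
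conditional covariance changes predictably. Here it does not, and we control
its jumps with the GHS and Ginibre inequalities.

In the next section we state the results and derive the representation from an
estimate on small clusters. In Section~\ref{sec-volume} we prove that estimate,
then treat cluster sizes and the dimensions $d\geq6$, and finally verify that
the scales we need exist. Section~\ref{sec-discussion} discusses consequences
and open questions.

We point out what is not proved. As in~\cite{cn}, the limits are subsequence
limits. For $d=3,4$ we must also avoid scales below which the two-point
function might behave irregularly. No such scales are expected to exist, but we
only show that there are many others. The crossing bound itself remains open.

\section{Ising (Euclidean) Field}\label{sec-field}

We consider the nearest neighbor Ising model on $\Z^d$, $d\geq3$, with
Hamiltonian $-\sum_{\{x,y\}}S_xS_y$, at the critical inverse temperature
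$\beta_c$. Let $P$ be the infinite-volume FK measure, coupled with the spins by
giving independent symmetric signs to the clusters~\cite{es}. Then
$\tau_c(y-x)=\langle S_xS_y\rangle_c=P(x\leftrightarrow y)$. We write $C_x$ for
the cluster of $x$ and $\sum_C$ for a sum over clusters. All clusters are
finite~\cite{ads}. Hence the partition of a finite set into clusters is the
limit in law of its analogue in large boxes with free boundary condition, and
it suffices to prove our estimates uniformly in such boxes.

Let $|x|$ be the sup norm, let $\Lambda_L=[0,L)^d\cap\Z^d$ for integer
$L\geq1$, and put
\[
M_L^2=\sum_{x,y\in\Lambda_L}\tau_c(y-x),\qquad
\chi(r)=\sum_{|x|\leq r}\tau_c(x).
\]
The field and the cluster volume measures at lattice spacing $1/L$ are
\[
\Phi^L=M_L^{-1}\sum_xS_x\,\delta_{x/L},\qquad
\mu^L_C=M_L^{-1}\sum_{x\in C}\delta_{x/L}.
\]
This is the normalization of~\cite{cn}: $\Phi^L([0,1)^d)$ has variance one. Let
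$\psi(z)=e^{-|z|}$. The triangle inequality over unit cubes gives
$E\sum_C\mu_C^L(\psi)^2=E\Phi^L(\psi)^2\lesssim1$, where $\lesssim$, $\gtrsim$
and $\asymp$ allow constants depending on $d$. So we can list the measures as
$\mu^L_1,\mu^L_2,\dots$ in decreasing order of $\mu^L_C(\psi)$, breaking ties
without looking at the signs. Then $\Phi^L=\sum_j\eta_j\mu_j^L$ with i.i.d.\
signs $\eta_j$ independent of the measures.

We use the following classical facts about finite ferromagnets with nonnegative
fields. Correlations are nonnegative and increase with the couplings and fields
(GKS). Third cumulants of spins are nonpositive (GHS~\cite{ghs}). For two
independent copies $S,S'$, products of factors $S_u\pm S_u'$ have nonnegative
mean (Ginibre~\cite{ginibre}). In zero field, the four-point function is at most
the sum over the three pairings (Lebowitz~\cite{lebowitz}). For finite
$H\subset\Z^d$, let $\tau_H(u,v)$ be the zero-field two-point function on $H$
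with free boundary condition, taken to be $0$ unless $u,v\in H$. If the bonds
meeting $U$ have coupling $\beta$, and $y\in U$, $z\notin U$, then the
Simon--Lieb inequality~\cite{simon,lieb} gives
\begin{equation}\label{eq-sl}
\tau_H(y,z)\leq\beta\sum_{u\in U,\,v\notin U,\,u\sim v}\tau_U(y,u)\,\tau_H(v,z).
\end{equation}
We also use four known facts about the model on $\Z^d$.
\begin{itemize}
\item[(A)] $\tau_c(x)\lesssim(1+|x|)^{2-d}$, and $\tau_c(y)\geq\tau_c(x)$ if
$\sum_i|y_i|\leq|x|$~\cite{fss,mms}.
\item[(B)] $\chi(r')/r'^2\lesssim\chi(r)/r^2$ for $1\leq r\leq r'$. This is the
sliding-scale infrared bound of~\cite{adc}.
\item[(C)] For $|x|\geq2$, $\tau_c(x)\gtrsim|x|^{2-d}$ if $d\geq5$ and
$\tau_c(x)\gtrsim(|x|^2\log|x|)^{-1}$ if $d=4$. If $d=3$ and $n$ is large,
$\tau_c(ne_1)\gtrsim[\chi(4n)+n\sum_{k=0}^{4n}(k+2)\tau_c(ke_1)]^{-1}$~\cite{dcp}.
\item[(D)] Let $d\geq5$ and $\beta=\beta_c-\theta$ with
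$0<\theta\leq\beta_c/2$. Then there is a set $U\ni0$ of diameter
$\lesssim\theta^{-1/2}$ with
$\beta\sum_{u\in U,v\notin U,u\sim v}\tau_U(0,u)<1/2$, and
$\langle S_0S_x\rangle_\beta\lesssim(1+|x|)^{2-d}e^{-c\sqrt\theta|x|}$~\cite{dcp}.
\end{itemize}
From (A), (B) and lattice symmetry,
\begin{equation}\label{eq-compare}
M_L^2\asymp L^d\chi(L),\qquad
\tau_c(x)\lesssim\chi(r)/r^d\quad\text{for } r\geq1,\ |x|\geq r/2 .
\end{equation}

The role of the decay hypothesis of~\cite{cn} is played by the following
condition. Set
\[
\rho(r)=\big(\chi(r)^3/r^d\big)^{1/2},\qquad
s(\ell)=\sum_{k\geq0:\,2^k\leq\ell}\rho(2^k),
\]
and call $L$ \emph{$R$-regular} if $s(L)\leq R\rho(L)$. Roughly, this asks that
$\chi$ grow faster than $r^{d/3}$ below the scale $L$. If $\chi(r)\asymp r^2$,
that is the condition $d<6$. The scale $L=1$ is always $1$-regular.

\begin{proposition}\label{prop-regular}
There is $R=R(d)$ with the following property. For $d=5$, every $L$ is
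$R$-regular. Among the scales $2,4,\dots,2^n$, all but $O(\log n)$ are
$R$-regular if $d=4$, and at least $n/3-O(\log n)$ are $R$-regular if $d=3$.
\end{proposition}

Our main result is the next theorem. Measures carry the vague topology, and
sequences of measures the product topology.

\begin{theorem}\label{thm-main}
(a) Let $d\in\{3,4,5\}$ and $R<\infty$. Every sequence of $R$-regular scales
$L\to\infty$ has a subsequence along which
\[
\big(\Phi^L,(\mu_j^L)_j,(\eta_j)_j\big)\ \longrightarrow\
\big(\Phi^0,(\mu_j)_j,(\eta_j)_j\big)
\]
in law, the field converging in $H^{-p}_{loc}(\R^d)$ for each $p>d/2$. The
$\mu_j$ are finite measures, independent of the i.i.d.\ signs $\eta_j$. The
field $\Phi^0$ is not identically zero, and $\Phi^0=\sum_j\eta_j\mu_j$, the sum
converging almost surely and in $L_2$ in the same spaces. For $d=5$ the $\mu_j$
have bounded support.

(b) Let $d\geq6$. Then $E\sum_j\mu_j^L(Q)^3\to0$ as $L\to\infty$, for every
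bounded $Q$.
\end{theorem}

In case (b) all the cluster measures vanish in the limit. The field does not,
since $\Phi^L([0,1)^d)$ has variance one and fourth moment at most three. So the
FK representation~(\ref{eq-rep}) fails along every sequence.

The proof also gives information on the size of a single cluster. Let $\pi(n)$
be the probability that $C_0$ contains a site $x$ with $|x|>n$.

\begin{theorem}\label{thm-size}
Let $d\in\{3,4,5\}$ and $R<\infty$. There are $K,\varepsilon>0$ such that for
all $R$-regular $L$ and all $N\geq1$,
\begin{equation}\label{eq-tail}
P(|C_0|\geq NM_L)\leq KN^{-\frac{d-2}{d+2}}\,\frac{M_L}{L^d},\qquad
P(|C_0|\geq\varepsilon M_L)\geq\frac{M_L}{12L^d}.
\end{equation}
In particular $P(|C_0|\geq n)\lesssim n^{-(d-2)/(d+2)}$ for all $n\geq1$. For
$d=5$,
\[
P(|C_0|\geq n)\asymp n^{-3/7},\qquad \pi(n)\asymp n^{-3/2}.
\]
\end{theorem}

The last estimate proves the conjecture of~\cite{egps}, to which its lower half
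is due. For $d=3$ we get $\pi(n)\leq P(|C_0|\geq n)\lesssim n^{-1/5}$, which
improves the infinite-volume bound of~\cite{pei}.

We now derive the representation from Theorem~\ref{thm-size} and
Proposition~\ref{prop-small} below.

\medskip\noindent{\bf Proof of Theorem~\ref{thm-main}(a).}
Fix $Q=[-k,k)^d$. Constants $K$ may depend on $k$ and $R$. Put
$W=\sum_j\mu_j^L(Q)^2$ and $X=\sum_j\mu_j^L(\psi)^2$. Since $W$ is the
conditional mean of $\Phi^L(Q)^2$ given the bonds, Lebowitz' inequality gives
$EW^2\leq K$. Proposition~\ref{prop-small} with $h=1/(\varepsilon M_L)$ gives,
for $\varepsilon\leq1$,
\begin{equation}\label{eq-nodust}
E\sum_j\mu_j^L(Q)^2\,\one\{\mu_j^L(Q)\leq\varepsilon\}\leq K\sqrt\varepsilon .
\end{equation}
By the choice of ordering, $\mu_j^L(Q)\leq e^k(X/j)^{1/2}$. Hence
\begin{equation}\label{eq-cut}
E\sum_{j>J}\mu_j^L(Q)^2\leq K\sqrt\varepsilon
+E\big[W;\,X>J\varepsilon^2e^{-2k}\big]
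\leq K\sqrt\varepsilon+\frac{K}{\varepsilon\sqrt J}.
\end{equation}
So the left side tends to zero as $J\to\infty$, uniformly over $R$-regular $L$.

As $EW\leq K$ for every $k$, the sequence $(\mu_j^L)_j$ is tight. Pass to a
subsequence with limit $(\mu_j)_j$. By Fatou's lemma the limit satisfies the
bound~(\ref{eq-cut}) on the interior $Q^\circ$ of $Q$. Let $\varphi$ be smooth
with support in $Q^\circ$. For $p>d/2$, taking Fourier transforms shows that
$\mu\mapsto\varphi\mu$ is continuous into $H^{-p}$, with norm at most a constant
times $\mu(Q^\circ)$. The signs are orthogonal, so
\[
E\Big\|\sum_{j>J}\eta_j\varphi\mu_j^L\Big\|^2_{H^{-p}}
=E\sum_{j>J}\|\varphi\mu_j^L\|_{H^{-p}}^2\longrightarrow0
\]
uniformly in $L$, and likewise for the limit. Thus $\sum_j\eta_j\varphi\mu_j$
is a martingale bounded in $L_2$, and converges almost surely and in $L_2$. The
sums over $j\leq J$ converge jointly with the measures and signs, so the full
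sums do as well. Fourth moments of $\Phi^L(\varphi)$ are bounded, so
$E\Phi^0(\varphi)^2\geq1$ whenever $\varphi\geq\one_{[0,1]^d}$.

Finally, by Markov's inequality and~(\ref{eq-tail}),
\[
P\big(\exists j:\ \mu_j^L(Q^\circ)>\varepsilon,\ \mu_j^L(\R^d)>N\big)
\leq\frac{(2kL)^d}{\varepsilon M_L}P(|C_0|>NM_L)
\leq\frac K\varepsilon N^{-\frac{d-2}{d+2}} .
\]
The event is open, so the bound passes to the limit. Letting $N\to\infty$, and
then varying $k$ and $\varepsilon$, shows that every $\mu_j$ is finite. For
$d=5$, repeat this with $\mu_j^L(\{|z|>N\})>0$ as the second condition, using
$\pi(n)\lesssim n^{-3/2}$ and $M_L\asymp L^{7/2}$. \fbox{}

\section{Volume Measure}\label{sec-volume}

The representation was reduced above to the following proposition. It says that
clusters of volume much smaller than $M_L$ carry little of the variance,
whatever their diameter.

\begin{proposition}\label{prop-small}
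Let $d\in\{3,4,5\}$ and let $L$ be $R$-regular. For every finite nonempty
$\Lambda\subset\Z^d$ and $h>0$, with $\lambda=hM_L$,
\[
\frac1{|\Lambda|}E\sum_C|C\cap\Lambda|^2e^{-h|C\cap\Lambda|}
\leq K(d,R)\,\chi(L)\max\big(\lambda^{-1/2},\lambda^{-4/(d+2)}\big).
\]
\end{proposition}

The proof uses two lemmas about the free FK model on an arbitrary finite
$H\subset\Z^d$, at any temperature. Write $\tau=\tau_H$ and $E_H$ for the
expectation. For $f,g\geq0$ on $H$, put
\[
f(C)=\sum_{u\in C}f(u),\quad(\tau f)(u)=\sum_v\tau(u,v)f(v),\quad
\cE_g(C)=\sum_{u,v\in C}g(u)g(v)\tau(u,v).
\]
The first lemma is the reverse tree-graph inequality. The second is an averaged
Ising counterpart of Gladkov's three-point inequality for independent
percolation~\cite{gladkov}.

\begin{lemma}\label{lemma-reverse}
$\displaystyle\sum_u\tau(x,u)\,g(u)\,(\tau f)(u)
\leq3\,\big(E_H\cE_g(C_x)\big)^{1/2}\big(E_Hf(C_x)^2\big)^{1/2}.$
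\end{lemma}

\begin{lemma}\label{lemma-upper}
$E_H\,g(C_x)^2\leq3\,\cE_g(H)^{1/2}\,(\tau g)(x).$
\end{lemma}

We record a consequence of Lemma~\ref{lemma-upper}. Tile $\Z^d$ by translates
$D$ of $\Lambda_r$. Sites at distance at most $r$ lie in equal or touching
tiles, so for $\beta\leq\beta_c$ and any set $\Lambda$,
\begin{equation}\label{eq-pairs}
E_H\sum_{u,v\in C_x\cap\Lambda}\one\{|u-v|\leq r\}
\leq3^d\sum_DE_H|C_x\cap\Lambda\cap D|^2
\lesssim M_r\sum_{u\in\Lambda}\tau_H(x,u).
\end{equation}

\medskip\noindent{\bf Proof of Proposition~\ref{prop-small}.}
Work in a large box. Write $w=|C\cap\Lambda|$ and
\[
V=E\sum_Cw^2e^{-hw},\qquad T=E\sum_Cw^3e^{-hw}=-\,dV/dh .
\]
As in the ghost field method of~\cite{ab}, mark the sites of $\Lambda$
independently with probability $1-e^{-h}$. Let $H$ be the union of the clusters
with no marked site. The probability that a given set has no mark does not
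depend on the bonds. Hence, given $H$, the bonds in $H$ follow the free FK
measure on $H$. It follows that $V=EV_H$ and $T=ET_H$, where
$V_H=E_H\sum_Cw^2$ and $T_H=E_H\sum_Cw^3$.

Apply Lemma~\ref{lemma-reverse} with $f=g=\one_{\Lambda\cap H}$ and sum over
$x\in\Lambda\cap H$. Cauchy--Schwarz on both sides gives
\begin{equation}\label{eq-quenched}
\frac{V_H^2}{|\Lambda|}\leq\sum_{u\in\Lambda}(\tau_Hf)(u)^2
\leq3\Big(\sum_{x\in\Lambda\cap H}E_H\cE_g(C_x)\Big)^{1/2}T_H^{1/2}.
\end{equation}
By~(\ref{eq-compare}), for any $\ell\geq1$,
\[
\tau_H(u,v)\leq\tau_c(u-v)\lesssim\frac{\chi(\ell)}{\ell^d}
+\sum_{r=2^k\leq\ell}\frac{\chi(r)}{r^d}\,\one\{|u-v|\leq r\}.
\]
Since $M_r\chi(r)/r^d\leq\rho(r)$, (\ref{eq-pairs}) shows that the sum over $x$
in~(\ref{eq-quenched}) is $\lesssim s(\ell)V_H+\chi(\ell)\ell^{-d}T_H$. Average
over $H$, using Jensen on the left and Cauchy--Schwarz on the right:
\[
V^4/|\Lambda|^2\lesssim T\big(s(\ell)V+\chi(\ell)\ell^{-d}\,T\big).
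\]
This passes to infinite volume. For $v=V/|\Lambda|$ it says
\[
-\frac{dv}{dh}\gtrsim\min\Big(\frac{v^3}{s(\ell)},\
v^2\Big(\frac{\ell^d}{\chi(\ell)}\Big)^{1/2}\Big)
\qquad\text{for all }\ell\geq1 .
\]

Now let constants depend on $R$, and take $\ell=NL$ with $N\geq1$. By
regularity, (B) and $d<6$,
\[
s(NL)\lesssim N^{3-d/2}\rho(L),\qquad
\chi(NL)/(NL)^d\lesssim N^{2-d}\chi(L)/L^d .
\]
Also $\rho(L)\asymp\chi(L)^2/M_L$ and $(L^d/\chi(L))^{1/2}\asymp M_L/\chi(L)$.
So $y=v/\chi(L)$, as a function of $\lambda=hM_L$, satisfies
$-y'\gtrsim\min(y^3N^{d/2-3},\,y^2N^{d/2-1})$. The choice $N=\max(1,\sqrt y)$
gives $-y'\gtrsim\min(y^3,y^{(d+6)/4})$. Therefore
\[
\lambda\lesssim\int_{y(\lambda)}^\infty\frac{dz}{\min(z^3,z^{(d+6)/4})}
\lesssim
\begin{cases}
y(\lambda)^{-2}&\text{if }y(\lambda)\leq1,\\
y(\lambda)^{-(d+2)/4}&\text{if }y(\lambda)\geq1,
\end{cases}
\]
which is the claim. \fbox{}

\medskip\noindent{\bf Exploration of a cluster.}
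Both lemmas come from revealing $C_x$ in continuous time. Condition on
$S_x=+1$, which does not affect the law of the bonds. Give the bonds independent
exponential clocks of rate $2$, and call a bond open if its spins agree and its
clock is at most $\beta$. This is the coupling of~\cite{es}.

Start from $A=\{x\}$. By a fixed rule, choose an untreated bond from $A$ to a
site $b\notin A$. Let its time run from $0$ to $\beta$ at unit speed. If the
bond is found to be open, stop at that moment and add $b$ to $A$. Repeat until
no such bond is left. This happens at a bounded time $\zeta$, and then $A=C_x$.

Given the spins, a bond $\{a,b\}$ is not found open by time $t$ with probability
$e^{-t(1+S_aS_b)}$. So, given the history, the spins form an Ising model with
$S=+1$ on $A$ and with each coupling reduced by the time spent on its bond. This
is a ferromagnet on $H\setminus A$ with nonnegative fields. Let $m_u$ and
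$c(u,v)$ be its means and covariances. By GKS and GHS, $m_u\geq0$ and
$0\leq c(u,v)\leq\tau(u,v)$. At time $0$,
\[
m_u=\tau(x,u),\qquad c(u,v)=\tau(u,v)-\tau(x,u)\tau(x,v).
\]
At time $\zeta$, $m_u=\one\{u\in C_x\}$, and $c(u,v)=0$ if $u\in C_x$.

The current site $b$ joins $A$ at rate $\kappa=1+m_b$, and the effect is to
condition on $S_b=+1$. For a function $F$ of the current state, let $\Delta F$
be the resulting jump. Let $\cL F$ be the drift, that is, the time derivative
between jumps plus $\kappa\Delta F$. There are boundedly many jumps, so
\[
EF_\zeta-F_0=E\int_0^\zeta\cL F\,dt,\qquad
\cL(FG)=F\,\cL G+G\,\cL F+\kappa\,\Delta F\,\Delta G .
\]
The conditional mean of a function $O$ of the spins has zero drift and jump
$\langle O;S_b\rangle/\kappa$, where semicolons denote cumulants. Write
$\delta_u=\Delta m_u=c(u,b)/\kappa\geq0$ and $\delta(f)=\sum_uf(u)\delta_u$.
Then
\begin{equation}\label{eq-drift}
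\cL\,c(u,v)=-\kappa\delta_u\delta_v,\qquad
\Delta c(u,v)=\langle S_u;S_v;S_b\rangle/\kappa-\delta_u\delta_v ,
\end{equation}
and
\begin{equation}\label{eq-qv}
E_Hf(C_x)^2=(\tau f)(x)^2+E\int_0^\zeta\kappa\,\delta(f)^2\,dt .
\end{equation}
The third cumulant in~(\ref{eq-drift}) is nonpositive by GHS. Ginibre's
inequality bounds it from below, because
\[
\langle S_u;S_v;S_b\rangle+2m_u\,c(v,b)
=\tfrac12\big\langle(S_u+S_u')(S_v-S_v')(S_b-S_b')\big\rangle\geq0 .
\]
Hence
\begin{equation}\label{eq-jump}
\delta_u\delta_v\leq-\Delta c(u,v)\leq(2m_u+\delta_u)\delta_v ,
\end{equation}
and the product rule gives
\begin{equation}\label{eq-Y}
\kappa\,m_u\delta_u\delta_v\leq-\cL\big(m_u\,c(u,v)\big)
\leq3\kappa\,(m_u+\delta_u)\delta_u\delta_v .
\end{equation}

\medskip\noindent{\bf Proof of Lemma~\ref{lemma-reverse}.}
Put $G=\sum_ug(u)(m_u+\delta_u)\delta_u$, $a_1=\sum_ug(u)\tau(x,u)^2$ and
$a_2=(\tau f)(x)$. The product $m_u\,c(u,v)$ vanishes at time $\zeta$.
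Integrating the upper bound in~(\ref{eq-Y}) and summing against $g(u)f(v)$,
\begin{equation}\label{eq-first}
\sum_u\tau(x,u)g(u)(\tau f)(u)-a_1a_2\leq3E\int_0^\zeta\kappa\,G\,\delta(f)\,dt .
\end{equation}
To bound $G$, let $D=\tau(u,v)-c(u,v)\geq0$. By~(\ref{eq-drift})
and~(\ref{eq-jump}), $\cL D=\kappa\delta_u\delta_v$ and
$\Delta D\geq\delta_u\delta_v$. Also $\cL(m_um_v)\geq0$ and
$\Delta(m_um_v)\geq0$. Therefore
\[
\cL(m_um_vD)\geq\kappa\delta_u\delta_v\big(m_um_v+\Delta(m_um_v)\big)
=\kappa\,(m_u+\delta_u)\delta_u\,(m_v+\delta_v)\delta_v .
\]
The product $m_um_vD$ starts at $\tau(x,u)^2\tau(x,v)^2$ and ends at
$\tau(u,v)\one\{u,v\in C_x\}$. Summing against $g(u)g(v)$,
\begin{equation}\label{eq-energy}
E\int_0^\zeta\kappa\,G^2\,dt\leq E_H\cE_g(C_x)-a_1^2 .
\end{equation}
By~(\ref{eq-first}), (\ref{eq-energy}) and~(\ref{eq-qv}), the left side in the
lemma is at most
\[
a_1a_2+3\big(E_H\cE_g(C_x)-a_1^2\big)^{1/2}\big(E_Hf(C_x)^2-a_2^2\big)^{1/2}.
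\]
Cauchy--Schwarz in $\R^2$ finishes the proof. \fbox{}

\medskip\noindent{\bf Proof of Lemma~\ref{lemma-upper}.}
Let $\sigma^2=\cE_g(H)$, which we may assume positive. The process
$X=\sum_ug(u)m_u$ is a nonnegative martingale with $X_0=(\tau g)(x)\leq\sigma$
and $X_\zeta=g(C_x)$. Since $c\leq\tau$, the conditional variance of
$\sum_ug(u)S_u$ never exceeds $\sigma^2$. So the same holds for the conditional
variance of $X_\zeta$. By Cauchy--Schwarz the jumps $\delta(g)$ are at most
$\sigma$, and $X$ does not increase between jumps. Let $t$ be the first time
that $X>\sigma$, or $\zeta$ if there is none. Then $X_t\leq2\sigma$, and
\[
EX_\zeta^2=EX_t^2+E(X_\zeta-X_t)^2
\leq2\sigma X_0+\sigma^2P(X_t>\sigma)\leq3\sigma X_0 .\quad\fbox{}
\]

\medskip\noindent{\bf Proof of Theorem~\ref{thm-size}.}
Let $\Lambda$ increase to $\Z^d$ through cubes in
Proposition~\ref{prop-small}. The left side tends to $E|C_0|e^{-h|C_0|}$.
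Integrating in $h$ gives, for $\lambda=hM_L\leq1$,
\[
E\big(1-e^{-h|C_0|}\big)\leq K\lambda^{\frac{d-2}{d+2}}\chi(L)/M_L .
\]
With $\lambda=1/N$ and~(\ref{eq-compare}), this is the first bound
in~(\ref{eq-tail}). The case $L=1$ is the bound for all $n$.

Next let $w=|C\cap\Lambda_L|$. By~(\ref{eq-nodust}),
$E\sum_Cw^2\one\{w>\varepsilon M_L\}\geq M_L^2/2$ for a small $\varepsilon$.
(That estimate used only Proposition~\ref{prop-small}, and applies equally to
$[0,1)^d$.) By Lemma~\ref{lemma-upper}, $E\sum_Cw^3\leq3M_L^3$. Cauchy--Schwarz
now gives
\[
M_L/12\leq E\sum_Cw\,\one\{w>\varepsilon M_L\}\leq L^dP(|C_0|>\varepsilon M_L).
\]
For $d=5$ all scales are regular and $M_L\asymp L^{7/2}$, so
$P(|C_0|\geq n)\asymp n^{-3/7}$.

It remains to show that $\pi(n)\lesssim n^{-3/2}$ for $d=5$. We compare with
lower values of $\beta$, following the entropic method of~\cite{dm,egps}. The
new input is~(\ref{eq-energy}). Let $\pi_\beta(n)$ be the one-arm probability at
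$\beta=\beta_c-\theta\geq\beta_c/2$, at first in a large box.

Explore $C_0$, rescaling time so that each bond is run over $[0,1]$. The
possible histories then do not depend on $\beta$, and the jump rate is
$\beta\kappa$. Put $q=\partial_\beta\log(\beta\kappa)$, with the history held
fixed. The derivative in $\beta$ of the log-likelihood of the history is
$Z=\sum_{\rm jumps}q-\int q\,\beta\kappa\,dt$. This is the final value of a
martingale, so $EZ^2=E\int q^2\beta\kappa\,dt$. By Cauchy--Schwarz,
\[
\big|\partial_\beta\sqrt{\pi_\beta(n)}\big|\leq\tfrac12(EZ^2)^{1/2}.
\]
Now $\partial_\beta m_b$ is a sum of terms $\langle S_b;S_uS_v\rangle\geq0$ over
the remaining bonds, with weights at most one. By GHS each term is at most
$m_uc(b,v)+m_vc(b,u)$. On an untreated bond, $m_u\asymp m_v$ by GKS, and the one
bond being treated contributes at most $1$. Hence
$0\leq q\lesssim1+\sum_vm_v\delta_v$. The expected number of jumps is less than
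$E|C_0|$, and $E|C_0|\lesssim1/\theta$ by (D). So (\ref{eq-energy}) with $g=1$,
followed by (D) and~(\ref{eq-pairs}), gives
\[
EZ^2\lesssim E|C_0|+E\,\cE_1(C_0)
\lesssim\frac1\theta\sum_{r=2^k}r^{-3}e^{-cr\sqrt\theta}M_r
\lesssim\theta^{-5/4}.
\]
Integrating in $\beta$ and passing to infinite volume,
$\sqrt{\pi(n)}\leq\sqrt{\pi_{\beta_c-\theta}(n)}+K\theta^{3/8}$.

To bound the first term, list the sites with $|z|>n$ in the box as
$z_1,z_2,\dots$. Let $H_i$ be the complement of the clusters of
$z_1,\dots,z_{i-1}$. A site $y$ is connected to some $z_i$ with probability
$\sum_iE\tau_{H_i}(y,z_i)$. Apply~(\ref{eq-sl}) in each $H_i$ with the set $U$
of (D), and pass to infinite volume. This gives
$\pi_\beta(n)\leq\frac12\pi_\beta(n-n_0)$ for $n\geq n_0$, where
$n_0\lesssim\theta^{-1/2}$. (This form of the Simon--Lieb inequality is also
in~\cite{egps}.) Choose $\theta=K'/n^2$ with $K'$ large. Four iterations give
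$\pi_\beta(n)\leq\pi(n/2)/16$, so for large $n$,
\[
\sqrt{\pi(n)}\leq\tfrac14\sqrt{\pi(n/2)}+K''n^{-3/4}.
\]
As $2^{3/4}<4$, it follows that $\pi(n)\lesssim n^{-3/2}$. \fbox{}

\medskip
We turn to $d\geq6$. For $d>6$ the tree-graph bound is enough. For $d=6$ it
misses by a constant factor, and we need one more lemma. It says that a site
which is correlated with distant spins is also correlated with spins at every
shorter distance.

\begin{lemma}\label{lemma-near}
Let $d\geq5$, $\beta=\beta_c$ and $\varepsilon>0$. There is $K$ such that for
all large $r$, at any stage of the exploration in any finite $H$, and for every
$f\geq0$ vanishing within distance $r$ of $b$,
\[
\sum_zc(b,z)f(z)\leq\|\tau_cf\|_\infty
\Big(\varepsilon+\frac K{r^2}\sum_{|u-b|\leq r}c(b,u)\Big).
\]
\end{lemma}

\noindent{\bf Proof of Lemma~\ref{lemma-near}.}
We use a standard consequence of the switching lemma (see~\cite{af}): $c(u,v)$
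is the average of $\tau_{H'}(u,v)$ over a random set $H'\subset H\setminus A$
whose law does not depend on $u,v$. Indeed, $c(u,v)$ is the normalized weight of
the pairs of currents, with sources $\{u,v\}$ and $\emptyset$, whose sum does
not join $u$ to $A$. Conditioning on the cluster of $A$ gives the claim, with
$H'$ the complement of that cluster for two sourceless currents. So it suffices
to prove the lemma with $\tau_{H'}$ in place of $c$.

Lower the couplings within distance $r$ of $b$ from $\beta_c$ to
$\beta_c-\theta$, where $\theta=K'/r^2$. By Lebowitz' inequality and GKS, this
decreases $(\tau_{H'}f)(b)$ by at most
\[
2d\,\theta\,\|\tau_cf\|_\infty\sum_{|u-b|\leq r}\tau_{H'}(b,u).
\]
In the new model, start at $b$ and iterate~(\ref{eq-sl}) with translates of the
set $U$ of (D). We can do so $\gtrsim\sqrt{K'}$ times before leaving the ball,
and each step gains a factor $1/2$. For $K'$ large, what remains of
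$(\tau_{H'}f)(b)$ is therefore at most $\varepsilon\|\tau_cf\|_\infty$. \fbox{}

\medskip\noindent{\bf Proof of Theorem~\ref{thm-main}(b).}
Let $f=\one_{\Lambda_L}$ and $T=E\sum_Cf(C)^3$. Covering $Q$ by unit cubes, it
suffices to show $T=o(M_L^3)$. By (A) and (C),
\[
M_L^3\asymp L^{3(d+2)/2},\qquad(\tau_cf)(u)\lesssim L^2(1+|u|/L)^{2-d}.
\]
Work in a large box, and define a measure $\nu$ on states of the exploration by
\[
\nu(F)=\sum_{x\in\Lambda_L}E\int_0^\zeta\kappa F\,dt ,
\]
where the term $x$ refers to the exploration of $C_x$. Since $\kappa$ is the
jump rate, the $\nu$-measure of the states with $b=u$ is at most $(\tau_cf)(u)$.
Moreover $\delta(f)\leq(\tau_cf)(b)$. By~(\ref{eq-qv}),
\[
T\leq\sum_{x\in\Lambda_L}(\tau_cf)(x)^2+\nu\big(\delta(f)^2\big)
\lesssim L^{d+4}+\sum_u(\tau_cf)(u)^3\lesssim L^{d+6}.
\]
For $d>6$ this is $o(M_L^3)$.

Let $d=6$. Fix $N\geq1$ and $\varepsilon>0$, and let $\Gamma$ be the set of
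states with $|b|\leq NL$ and $\delta(f)\geq\varepsilon L^2$. The same bounds
give
\[
T\lesssim L^{10}+(N^{-6}+\varepsilon^2N^6)L^{12}+L^4\nu(\Gamma).
\]
So it is enough to prove $\nu(\Gamma)=o(L^8)$ for fixed $N$ and $\varepsilon$.
Constants may now depend on these two parameters, and $L$ is large.

Let $L^{1/4}\leq r\leq L^{1/2}$. The sites within distance $r$ of $b$ contribute
$O(r^2)=o(L^2)$ to $\delta(f)$. Apply Lemma~\ref{lemma-near}, with a small
enough constant, to the rest of $f$. We find that on $\Gamma$,
$\sum_{|u-b|\leq r}\delta_u\gtrsim r^2$. Since
$\delta_u\lesssim(1+|u-b|)^{-4}$, the same holds for the sum over the annulus
$A_r=\{u:\gamma r<|u-b|\leq r\}$, for a small constant $\gamma$. By
Cauchy--Schwarz, on $\Gamma$,
\begin{equation}\label{eq-annulus}
\sum_{u\in A_r}\delta_u^2\geq c_1r^{-2},\qquad\max_{u\in A_r}\delta_u\leq K_1r^{-4}.
\end{equation}

We next show that $m_u$ is seldom much smaller than $r^{-2}$ there. Fix
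$\alpha>0$ and put $\lambda=\alpha r^{-2}$. Let $\phi(m)=m^2$ for
$m\leq2\lambda$, continued linearly with slope $4\lambda$. Then
$0\leq\phi(m)\leq4\lambda m$, and by convexity
\[
\cL\phi(m_u)=\kappa\big[\phi(m_u+\delta_u)-\phi(m_u)-\phi'(m_u)\delta_u\big]
\geq\kappa\,\delta_u^2\,\one\{m_u+\delta_u\leq2\lambda\}.
\]
Integrating, and summing over $x$ and $u$,
\begin{equation}\label{eq-occupation}
\sum_{|u|\leq2NL}\nu\big(\delta_u^2\,\one\{m_u+\delta_u\leq2\lambda\}\big)
\leq4\lambda\sum_{|u|\leq2NL}(\tau_cf)(u)\leq K_2\,\alpha r^{-2}L^8 .
\end{equation}
For large $L$ we have $\delta_u\leq\lambda$ on $A_r$. So on $\Gamma$, each
$u\in A_r$ satisfies either $m_u+\delta_u\leq2\lambda$ or
$m_u\delta_u\geq\lambda\delta_u\geq(\alpha r^2/K_1)\delta_u^2$.
By~(\ref{eq-annulus}) and~(\ref{eq-occupation}),
\begin{equation}\label{eq-onescale}
\nu\Big(\one_\Gamma\sum_{u\in A_r}m_u\delta_u\Big)
\geq\frac\alpha{K_1}\big(c_1\nu(\Gamma)-K_2\,\alpha L^8\big).
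\end{equation}
On the other hand, the lower bound in~(\ref{eq-Y}) gives
$\nu(m_u\delta_u\delta(f))\leq(\tau_cf)(u)^2$, whence
\[
\nu\Big(\one_\Gamma\sum_{|u|\leq2NL}m_u\delta_u\Big)\lesssim L^8 .
\]
Sum~(\ref{eq-onescale}) over $\asymp\log L$ values of $r$ with disjoint annuli.
The result is $\nu(\Gamma)\lesssim(\alpha+1/(\alpha\log L))L^8$, with a constant
independent of $\alpha$ and of the box. Let $L\to\infty$ and then $\alpha\to0$.
\fbox{}

\medskip
It remains to verify that regular scales exist.

\medskip\noindent{\bf Proof of Proposition~\ref{prop-regular}.}
For $d=5$, (A) and (C) give $\rho(r)\asymp r^{1/2}$, and there is nothing more
to prove. Otherwise let $\gamma=1/2$ if $d=4$ and $\gamma=3/4$ if $d=3$, and put
\[
a_k=\sup_{j\geq k}4^{-j}\chi(2^j),\qquad b_k=\gamma k+\log_2a_k .
\]
By (B), $a_k\asymp4^{-k}\chi(2^k)$, so
$\rho(2^k)\asymp2^{(6-d-3\gamma)k/2}\,2^{3b_k/2}$. Here $6-d-3\gamma>0$. Hence
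$2^k$ is $R$-regular, for a fixed $R$, whenever $b_k=\max_{j\leq k}b_j$. As
$a_k$ is nonincreasing, $b_k-b_{k-1}\leq\gamma$. So the number of such $k$ in
$[1,n]$ is at least $(\max_{k\leq n}b_k-b_0)/\gamma$.

For $d=4$, (C) gives $a_n\gtrsim1/n$, so $b_n\geq n/2-O(\log n)$, as needed.

For $d=3$, put $y_j=2^{-j}\chi(2^j)$ and apply (C) at distance $2^{n-2}$.
By~(\ref{eq-compare}), the left side is $\lesssim4^{-n}y_n$ and the bracket is
$\lesssim2^n\sum_{j\leq n}y_j$. Thus $y_n\sum_{j\leq n}y_j\gtrsim2^n$, and some
$j\leq n$ has $y_j\gtrsim2^{n/2}/\sqrt n$. For this $j$,
\[
b_j\geq n/2-j/4-O(\log n)\geq n/4-O(\log n),
\]
which gives the count $n/3-O(\log n)$. \fbox{}

\section{Discussion}\label{sec-discussion}

Together with the planar results, Theorem~\ref{thm-main} determines the
dimensions in which the critical Ising field has scaling limits of the
form~(\ref{eq-rep}) built from FK clusters: they are $2\leq d\leq5$. The
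threshold is the upper critical dimension of the FK model~\cite{egps}, and not
that of the spins. Indeed, for $d=4,5$ the field $\Phi^0$ is
Gaussian~\cite{aizenman,frohlich,adc}, and yet it is a sum of finite measures
with random signs. For the same reason, our result does not decide whether
$\Phi^0$ is Gaussian for $d=3$.

{\it Exceptional scales.\/} Suppose that for some $K>1$ and $\alpha>d/3$ one has
$\chi(Kr)\geq K^\alpha\chi(r)$ for all large $r$. Then $\rho$ grows
geometrically, all scales are $R$-regular for a single $R$, and
Theorem~\ref{thm-main}(a) applies to every sequence. For $d=3$ this asks for an
exponent above $1$, while the predicted growth exponent of $\chi$ is about
$1.96$. We do not know how to prove such a bound at every scale for $d=3$ or
$4$. The estimate $P(|C_0|\geq n)\lesssim n^{-(d-2)/(d+2)}$ is not affected by
this issue.

{\it Hyperscaling.\/} If $M_L$ grows like $L^{(d+2-\eta)/2}$,
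then~(\ref{eq-tail}) expresses the relation $\delta=(d+2-\eta)/(d-2+\eta)$ for
the exponent in $P(|C_0|\geq n)\approx n^{-1/\delta}$. This exponent need not be
the one for the magnetization in a field. For $d=5$ it equals $7/3$, whereas the
latter equals $3$~\cite{af}.

{\it Crossing probabilities.\/} The argument of~\cite{cn} bounds the number of
clusters of large diameter, while ours discards clusters of small volume. We
have not excluded many long clusters of negligible volume, although we have
shown that they cannot contribute to the field. Excluding them, and proving that
the measures $\mu_j$ have a unique limit, are natural next problems.

\end{document}
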